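\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\V{\mathcal V}
\def\Y{\mathcal Y}
\def\W{\mathcal W}
\def\U{\mathcal U}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\eps{\varepsilon}
\def\dd{\,\mathrm d}
\def\one{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[The flow in the exterior of an oscillating disc]{The Navier-Stokes flow in the exterior of an oscillating disc: Instability at arbitrarily small Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

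\begin{document}

\maketitle

\begin{abstract}
Let a disc rotate in a planar viscous fluid with time-periodic angular velocity $\alpha a(t/T)$. The associated periodic flow is explicit and bounded by $C\alpha/|x|$. In three dimensions every flow of this size is stable for small $\alpha$, and so is the planar flow around a disc in slow steady rotation. It is shown that this fails for time-dependent rotation in the plane. For long periods and $\alpha\log T$ below $8\pi$, linear and nonlinear stability are decided by the sign of an explicit function of $\alpha\log T$. In particular, for sinusoidal rotation of any sufficiently small amplitude the flow is stable if $\alpha\log T\le16$ and $T$ is large, and unstable if $17\le\alpha\log T\le25$. In the unstable case we determine the growth rate and prove that the solution with generic initial value does not converge to the periodic flow. Below $\alpha\log T=4\pi$ the periodic flow attracts all flows of finite energy, and the constant $4\pi$ is optimal.
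\end{abstract}

\section{Introduction}

This paper deals with the large time behaviour of a viscous incompressible fluid outside an obstacle whose angular velocity depends on time. We prove that in the plane the flow can be unstable however slowly the obstacle turns, and we locate the onset of the instability.

For general time-dependent rotation and outflow in $\R^d$, $d\ge2$, Hansel and Rhandi \cite{HR} constructed the evolution system of the linearized problem and local mild solutions of the nonlinear one. Their estimates hold on bounded time intervals. The question left open is global in time: does a slow motion of the obstacle always produce a stable flow?

We study this question in the simplest planar situation. Let $\Omega:=\{x\in\R^2:|x|>1\}$ and consider
\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
u_t-\Delta u+u\cdot\nabla u+\nabla\mathrm p&=&0&\text{in }(0,\infty)\times\Omega,\\
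\dv u&=&0&\text{in }(0,\infty)\times\Omega,\\
u(t,x)&=&\omega(t)x^\perp&\text{on }(0,\infty)\times\partial\Omega,
\end{array}\right.
\end{equation}
for fields $u$ of finite energy, where $x^\perp=(-x_2,x_1)$. Rotations leave $\Omega$ invariant, so no change of coordinates is needed. The angular velocity is
\begin{equation}\label{omega}
\omega(t)=\alpha\,a(t/T),\qquad a(\tau)=\sum_{n\text{ odd}}a_ne^{2\pi in\tau},\qquad |a|\le1,
\end{equation}
where $a$ is a real trigonometric polynomial. The main example is $a(\tau)=\cos2\pi\tau$. The amplitude $\alpha>0$ is the Reynolds number. Problem \eqref{NS} has the classical $T$-periodic solution
\begin{equation}\label{w}
w=\Gamma\,\frac{x^\perp}{|x|^2},\qquad
\Gamma=\alpha\sum_n a_ne^{2\pi int/T}\,\frac{|x|K_1(k_n|x|)}{K_1(k_n)},\qquad k_n^2=\frac{2\pi in}{T},\quad\re k_n>0,
\end{equation}
with $K_1$ the modified Bessel function. This flow decays exponentially in space, and $|w|\le C\alpha/|x|$ uniformly in large $T$.

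All experience with related problems suggests that $w$ is stable once $\alpha$ is small. In bounded domains small periodic flows are stable by the energy method, see Serrin \cite{Serrin}. In three-dimensional exterior domains Hardy's inequality gives the same conclusion for flows bounded by a small multiple of $1/|x|$. There, global $L^p$-$L^q$ estimates were proved by Hishida and Shibata \cite{HS} for constant rotation. Hishida \cite{H1,H2} extended them to the evolution system of \cite{HR}. For the resulting theory of attainability and of small time-periodic flows we refer to Takahashi \cite{Ta}, Galdi \cite{Ga} and Asami \cite{As}.

In the plane Hardy's inequality fails. It can be restored by imposing symmetry on the perturbations, see Yamazaki \cite{Ya}, and Guillod \cite{Gu} examined how far the energy method reaches without symmetry. The work closest to ours is due to Maekawa \cite{Ma}. He proved that for small \emph{constant} $\omega$ the solution $\omega x^\perp/|x|^2$ of \eqref{NS} is asymptotically stable under small $L^2$-perturbations. Steady flows around slowly rotating obstacles of general shape were constructed by Higaki, Maekawa and Nakahara \cite{HMN}; see Higaki \cite{Hi} for linear stability near the disc. The known instability of the flow \eqref{w}, found by Seminara and Hall \cite{SH}, is three-dimensional and needs a large Taylor number.

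We show that, in contrast to all these results, no smallness of $\alpha$ makes $w$ stable for all periods. Thus the three-dimensional small data theory has no planar counterpart, and Maekawa's theorem does not extend to time-dependent rotation. The critical Reynolds number tends to zero like $1/\log T$, and we compute the constant.

\subsection*{Notations}
We write $H:=L^2_\sigma(\Omega)$ and $\V:=H\cap H^1_0(\Omega)^2$, and $A$ is the Stokes operator in $H$. The norm and scalar product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$, both on $\Omega$ and on $(0,\infty)$. Polar coordinates are $(r,\vartheta)$, and $s:=\log r$. Throughout,
\[
S:=\tfrac12\log T,\qquad \xi:=\tfrac18\,\alpha\log T,\qquad\text{so that}\quad\alpha=\frac{4\xi}{S}.
\]
The mean over a time interval of length $T$ is denoted by $\langle\cdot\rangle$. Finally $c(z):=z\cot z$ for $|z|<\pi$, with $c(0)=1$.

\section{Main results and strategy of proofs}

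We write $u=w+v$ and introduce the forms
\[
\fa_t(v,\varphi):=(\nabla v,\nabla\varphi)+(w(t)\cdot\nabla v+v\cdot\nabla w(t),\varphi),\qquad v,\varphi\in\V.
\]
The linearized problem with a source $G\in L^2_{\rm loc}([0,\infty);L^2(\Omega)^{2\times2})$ is
\begin{equation}\label{lin}
\frac{\mathrm d}{\mathrm dt}(v,\varphi)+\fa_t(v,\varphi)=(G,\nabla\varphi)\quad\text{for all }\varphi\in\V,\qquad v(0)=v_0,
\end{equation}
and \eqref{NS} is the case $G=v\otimes v$. Since $w$ and $\nabla w$ are bounded, the classical two-dimensional theory applies (see \cite{So}). For $v_0\in H$ both problems have a unique solution in $C([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);\V)$, and it satisfies the energy identity. We denote by $\U$ the monodromy operator $v_0\mapsto v(T)$ of \eqref{lin} with $G=0$.

The stability of $w$ is governed by the function
\begin{equation}\label{kappa}
\kappa(\xi):=\int_0^1\xi a(\tau)\cot\big(\xi a(\tau)\big)\dd\tau,\qquad0\le\xi<\pi.
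\end{equation}
It is nonincreasing, and $\kappa(0)=1$.

In the two theorems below we fix a profile $a$ as in \eqref{omega}, a number $\xi_1\in(0,\pi)$ and $\eps>0$. The constants $T_0$, $C$ and $\eta_0$ depend only on these data.

\begin{theorem}\label{thm:lin}
There is $T_0$ such that the following holds for $T\ge T_0$ and $0<\xi\le\xi_1$.
\begin{itemize}
\item[(a)] If $\kappa(\xi)\ge\eps$, then every solution of \eqref{lin} satisfies
\begin{equation}\label{linest}
\sup_{t\ge0}\|v(t)\|^2+\int_0^\infty\|\nabla v\|^2\dd t\le C\Big(\|v_0\|^2+\int_0^\infty\|G\|^2\dd t\Big).
\end{equation}
\item[(b)] If $\kappa(\xi)\le-\eps$, then $\U$ has an eigenvalue $e^{\lambda T}$ with $\lambda>0$ and
\begin{equation}\label{rate}
\Big|\frac{\log\lambda}{\log T}+1+\frac1{|\kappa(\xi)|}\Big|\le\frac{C}{\sqrt{\log T}}.
\end{equation}
\end{itemize}
\end{theorem}

The same criterion holds for the nonlinear problem. Let $u$ be the solution of \eqref{NS} with $u(0)=w(0)+v_0$.

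\begin{theorem}\label{thm:nl}
There are $T_0$ and $\eta_0>0$ such that the following holds for $T\ge T_0$ and $0<\xi\le\xi_1$.
\begin{itemize}
\item[(a)] If $\xi\le\frac\pi2-\eps$, then $\|u(t)-w(t)\|$ decreases to zero for every $v_0\in H$.
\item[(b)] If $\kappa(\xi)\ge\eps$, $v_0\in H$ and $\|v_0\|\le\eta_0$, then $\|u(t)-w(t)\|\le C\|v_0\|$ for all $t\ge0$, and $\|u(t)-w(t)\|\to0$ as $t\to\infty$.
\item[(c)] If $\kappa(\xi)\le-\eps$, then there is $\eta>0$, depending also on $\alpha$ and $T$, such that
\[
\limsup_{t\to\infty}\|u(t)-w(t)\|\ge\eta
\]
for all $v_0$ in a dense $G_\delta$ subset of $\V$. In particular, $w$ is unstable in the sense of Lyapunov.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Let $\omega(t)=\alpha\cos(2\pi t/T)$. There are $\alpha_0>0$ and $T_0$ such that for every $0<\alpha\le\alpha_0$ the flow $w$ is asymptotically stable if $T_0\le T\le e^{16/\alpha}$, and linearly and nonlinearly unstable if
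\[
e^{17/\alpha}\le T\le e^{25/\alpha}.
\]
\end{corollary}

\begin{proof}
The partial fraction expansion of the cotangent and the identity $\int_0^1(1-y\cos^22\pi\tau)^{-1}\dd\tau=(1-y)^{-1/2}$ give
\[
\kappa(\xi)=1-2\sum_{n=1}^\infty\Big[\Big(1-\frac{\xi^2}{n^2\pi^2}\Big)^{-1/2}-1\Big].
\]
For the terms $n\ge2$ we use $\frac y2\le(1-y)^{-1/2}-1\le\frac y{2(1-y)}$. The sum is then at most $0.297+0.146$ for $\xi=2$ and at least $0.3577+0.1475$ for $\xi=17/8$. Hence $\kappa(2)>0.1$ and $\kappa(17/8)<-0.01$. Apply the theorems with $\xi_1=25/8<\pi$ and $\eps=0.01$.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(a)] The threshold $\xi=\pi/2$ in Theorem \ref{thm:nl}(a), that is $\alpha\log T=4\pi$, is the best one valid for all profiles. Indeed, the Fej\'er means of the square wave satisfy \eqref{omega}, and for them $\kappa(\xi)\to\xi\cot\xi$, which is negative on $(\pi/2,\pi)$.
\item[(b)] The unstable periods are exponentially long in $1/\alpha$, and by Theorem \ref{thm:nl}(a) this cannot be avoided. The growth rate \eqref{rate} is exponentially small, so the instability is invisible to any expansion in powers of $\alpha$.
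\item[(c)] We do not treat $\xi\ge\pi$ or obstacles other than the disc. Nor do we identify the flow into which the instability develops.
\end{itemize}
\end{remark}

Let us describe the mechanism; this paragraph is heuristic and is not used in the proofs. For $1\ll r\ll\sqrt T$ the flow $w$ is close to the vortex $\omega(t)x^\perp/|x|^2$. A slowly varying stream, with complex amplitude $V(s)$, adjusts to this vortex instantaneously. It obeys $4V_s+2i\omega V=\text{const}$ and $V(0)=0$, so its direction turns as $s$ grows. (The exponent $-i\omega/2$ is the leading term of $1-\sqrt{1+i\omega}$, which is familiar from the steady problem \cite{HW,Ma}.) Seen from the distance $\sqrt T$, the disc and its vortex then experience a lift proportional to $\omega$ and a drag proportional to $\omega\cot(\omega S/4)$. The lift cancels over a period, and the mean drag coefficient is $4\pi\kappa(\xi)/S$. If $\kappa(\xi)<0$, the disc pushes any ambient stream forward. In two dimensions an arbitrarily weak localized gain suffices to create a growing mode, as for weakly coupled Schr\"odinger operators \cite{Si}.

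In Section \ref{sec:polar} we reduce \eqref{lin} to a problem on a half-line. There we show that, on average over a period, the energy form is coercive up to one scalar term with coefficient close to $\kappa(\xi)$. This gives stability in Section \ref{sec:stable}. In Section \ref{sec:unstable} we remove the bad direction by a rank-one perturbation, in the manner of Birman and Schwinger. The eigenvalue problem becomes one real equation, which we evaluate with an explicit test function. Section \ref{sec:nl} treats the nonlinear problem.

From now on $0<\xi\le\xi_1$, so that $\alpha\le4\pi/S$, and $T$ is assumed to be large in terms of $a$, $\xi_1$ and $\eps$.

\section{The linearized problem in polar coordinates}\label{sec:polar}

We regard $\Gamma$ as a function of $(t,s)$ and put $\beta:=2\Gamma-\Gamma_s$.

\begin{lemma}\label{lem:w}
For all $t$ and all $s\ge0$,
\begin{equation}\label{Gamma}
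|\Gamma-\omega(t)\one_{s<S}|+|\beta-2\omega(t)\one_{s<S}|\le C\alpha e^{-|s-S|}.
\end{equation}
Moreover, for $v\in\V$,
\begin{equation}\label{hardy}
\big\||w||v|\big\|\le C\|\nabla v\|,\qquad|\fa_t(v,v)|\le C\|\nabla v\|^2.
\end{equation}
\end{lemma}

\begin{proof}
On the rays $\arg z=\pm\pi/4$ the function $\Psi(z)=zK_1(z)$ satisfies
\[
|\Psi(z)-1|+|z\Psi'(z)|\le C|z|,\qquad|\Psi(z)|+|z\Psi'(z)|\le C|z|^{-1}.
\]
The quotient in \eqref{w} equals $\Psi(k_nr)/\Psi(k_n)$, where $|k_nr|=\sqrt{2\pi|n|}\,e^{s-S}$ and $\Psi(k_n)=1+O(e^{-S})$. This gives \eqref{Gamma}.

Since $v$ vanishes for $s=0$, we have $|v|^2\le s\int_0^\infty|\partial_sv|^2\dd s$ on each ray. Therefore
\[
\big\||w||v|\big\|^2\le\|\nabla v\|^2\int_0^\infty s\,\Gamma^2\dd s\le C\alpha^2S^2\|\nabla v\|^2,
\]
and $\alpha S\le4\pi$. The last estimate follows from $\fa_t(v,v)=\|\nabla v\|^2-(v\cdot\nabla v,w)$.
\end{proof}

Let $\Pi$ be the projection onto the fields whose polar components are linear combinations of $\cos\vartheta$ and $\sin\vartheta$, with coefficients depending on $r$. By rotational invariance, $\Pi\V$ and $(1-\Pi)\V$ are orthogonal with respect to $(\cdot,\cdot)$, $(\nabla\cdot,\nabla\cdot)$ and $\fa_t$. A field $v\in(1-\Pi)\V$ has mean zero on every circle $|x|=r$, so $\|v/|x|\|\le\|\nabla v\|$. As $|w|\le C\alpha/|x|$, we obtain
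\begin{equation}\label{other}
\fa_t(v,v)\ge\tfrac12\|\nabla v\|^2,\qquad v\in(1-\Pi)\V.
\end{equation}

To describe $\Pi\V$ we use the space of complex-valued functions
\[
\Y:=\Big\{q\in H^1_0(0,\infty):\ e^sq\in L^2(0,\infty),\ \int_0^\infty q\dd s=0\Big\}.
\]
For $q\in\Y$ we always write
\[
V(s):=\int_0^sq=-\int_s^\infty q,\qquad\|q\|_D^2:=\|q_s\|^2+4\|q\|^2,\qquad v[q]:=\nabla^\perp\re\big(rV(s)e^{i\vartheta}\big).
\]
Note that $|V(s)|\le\sqrt s\,\|q\|$. The norm of $\Y$ is $(\|q\|_D^2+\|e^sq\|^2)^{1/2}$. Finally we set
\[
\fb_t(q,p):=\int_0^\infty\big(q_s\bar p_s+4q\bar p+i(\Gamma q+\beta V)\bar p\big)\dd s,\qquad q,p\in\Y.
\]

\begin{lemma}\label{lem:red}
The map $q\mapsto v[q]$ is a real-linear isomorphism from $\Y$ onto $\Pi\V$, and
\[
(v[q],v[p])=\pi\re\int_0^\infty e^{2s}q\bar p\dd s,\qquad\|\nabla v[q]\|^2=\pi\|q\|_D^2,\qquad\fa_t(v[q],v[p])=\pi\re\fb_t(q,p).
\]
\end{lemma}

\begin{proof}
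A field $v\in\Pi\V$ has a stream function $\re(rVe^{i\vartheta})$. With $q=V_s$, the boundary condition reads $V(0)=q(0)=0$, and
\[
\|v\|^2=\pi\int_0^\infty\big(|V+q|^2+|V|^2\big)e^{2s}\dd s=\pi\int_0^\infty|q|^2e^{2s}\dd s.
\]
In particular $V(\infty)=0$. Conversely, $q\in\Y$ implies $e^sV\in L^2$ by the one-dimensional Hardy inequality. Next, $\curl v=r^{-1}\re((q_s+2q)e^{i\vartheta})$. Together with $\|\nabla v\|=\|\curl v\|$ this gives the second identity.

The radial component of $v$ is $\re(-iVe^{i\vartheta})$, and $\curl w=r^{-2}\Gamma_s$. Hence
\begin{align*}
\curl(w\cdot\nabla v+v\cdot\nabla w)&=r^{-3}\re\Big(i\big[\Gamma(q_s+2q)-(\Gamma_{ss}-2\Gamma_s)V\big]e^{i\vartheta}\Big)\\
&=r^{-3}\re\Big(i\,\partial_s(\Gamma q+\beta V)\,e^{i\vartheta}\Big).
\end{align*}
We multiply by minus the stream function of $v[p]$, integrate with $\mathrm dx=r^2\dd s\dd\vartheta$, and integrate by parts in $s$. This yields the third identity.
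\end{proof}

Testing with $p$ and with $ip$, we see that $\Pi v=v[q]$ solves its part of \eqref{lin} if and only if
\begin{equation}\label{linq}
\frac{\mathrm d}{\mathrm dt}\int_0^\infty e^{2s}q\bar p\dd s+\fb_t(q,p)=g_t(p),\qquad p\in\Y.
\end{equation}
Here $g_t$ is the antilinear functional with $\pi\re g_t(p)=(G(t),\nabla v[p])$, so that $|g_t(p)|\le C\|G(t)\|\,\|p\|_D$.

The value $V(S)$ will play a special role. We replace it by a functional whose time derivative is controlled by the equation. Fix a smooth real function $p_0$ on $\R$ with $p_0(s)=0$ for $s\le-1$, $p_0(s)=-e^{-2s}$ for $s\ge0$, and $\int p_0=0$. Then $p_*:=p_0(\cdot-S)$ belongs to $\Y$, and we define
\[
Y(q):=\frac1T\int_0^\infty e^{2s}q\,p_*\dd s.
\]
Since $e^{2s}p_*=-T$ for $s\ge S$, we have, using \eqref{Gamma} for the last estimate,
\begin{equation}\label{Y}
|Y(q)-V(S)|\le C\|q\|_{L^2(S-1,S)},\qquad|Y(q)|\le C\sqrt S\,\|q\|,\qquad|\fb_t(q,p_*)|\le C\|q\|_D.
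\end{equation}

Let $\delta\in(0,\frac12)$ satisfy $\xi_1<(1-2\delta)\pi$, and put
\[
c_\delta(t):=(1-2\delta)\,c\Big(\frac{\xi a(t/T)}{1-2\delta}\Big),\qquad\kappa_\delta(\xi):=\langle c_\delta\rangle.
\]
Then $c_\delta$ is bounded, and $\kappa_\delta\to\kappa$ uniformly on $[0,\xi_1]$ as $\delta\to0$. Below, $\delta$ is always chosen in terms of $a$, $\xi_1$ and $\eps$, and the constants may depend on it.

\begin{lemma}\label{lem:point}
For all $t$ and all $q\in\Y$,
\[
\re\fb_t(q,q)\ge\delta\|q\|_D^2+\frac4S\,c_\delta(t)\,|Y(q)|^2.
\]
\end{lemma}

\begin{proof}
The term $i\Gamma|q|^2$ is imaginary. By \eqref{Gamma}, replacing $\beta$ by $2\omega\one_{s<S}$ causes an error of at most $C\alpha\sqrt S\|q\|^2\le CS^{-1/2}\|q\|^2$. Put $b:=\omega(t)/(4(1-2\delta))$ and $f:=e^{ibs}V$. Then $|b|S<\pi$ and
\[
4(1-2\delta)|q|^2+\re(2i\omega V\bar q)=4(1-2\delta)\big(|f_s|^2-b^2|f|^2\big).
\]
Since $f(0)=0$, Picone's identity gives
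\[
\int_0^S\big(|f_s|^2-b^2|f|^2\big)\dd s=\int_0^S|f_s-b\cot(bs)f|^2\dd s+\frac{c(bS)}{S}|f(S)|^2,
\]
where $b\cot(bs)$ means $1/s$ if $b=0$. As $bS=\xi a(t/T)/(1-2\delta)$, we arrive at
\[
\re\fb_t(q,q)\ge2\delta\|q\|_D^2+\frac4Sc_\delta(t)|V(S)|^2-CS^{-1/2}\|q\|^2.
\]
By \eqref{Y}, replacing $V(S)$ by $Y(q)$ costs another $CS^{-1/2}\|q\|^2$. Both errors are absorbed for large $S$.
\end{proof}

\begin{lemma}\label{lem:mean}
Let $I$ be an interval of length $T$ and let $q\in L^2(I;\Y)$. Suppose that $Y(t):=Y(q(t))$ is absolutely continuous, and put $y:=\langle Y\rangle$ and $J:=\int_I|Y'|\dd t$. Then
\[
\langle\re\fb_t(q,q)\rangle\ge\frac\delta2\langle\|q\|_D^2\rangle+\frac4S\kappa_\delta(\xi)|y|^2-CS^{-1/2}J^2.
\]
\end{lemma}

\begin{proof}
We have $|Y-y|\le J$ on $I$, and $|y|\le C\sqrt S\langle\|q\|_D\rangle$ by \eqref{Y}. Hence
\[
\frac4S\big|\langle c_\delta|Y|^2\rangle-\kappa_\delta|y|^2\big|\le\frac CS\big(|y|J+J^2\big)\le CS^{-1/2}\big(\langle\|q\|_D^2\rangle+J^2\big),
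\]
and the claim follows from Lemma \ref{lem:point}.
\end{proof}

\section{The linearized problem in the stable case}\label{sec:stable}

\begin{proof}[Proof of Theorem \ref{thm:lin}(a)]
Choose $\delta$ so small that $|\kappa_\delta-\kappa|\le\eps$ on $[0,\xi_1]$. Then $\kappa_\delta(\xi)\ge0$. Let $v$ solve \eqref{lin} and write $\Pi v=v[q]$. Taking $p=p_*$ in \eqref{linq} and using \eqref{Y}, we find
\[
T|Y'|\le C(\|q\|_D+\|G\|).
\]
On each interval $I$ of length $T$ this gives $J^2\le C\langle\|q\|_D^2+\|G\|^2\rangle$. Lemmas \ref{lem:red} and \ref{lem:mean}, together with \eqref{other}, now show that
\[
\int_I\fa_t(v,v)\dd t\ge\frac\delta4\int_I\|\nabla v\|^2\dd t-C\int_I\|G\|^2\dd t.
\]
We sum over the first $N$ periods and insert the result into the energy identity
\begin{equation}\label{energy}
\tfrac12\|v(t)\|^2+\int_0^t\fa_\tau(v,v)\dd\tau=\tfrac12\|v_0\|^2+\int_0^t(G,\nabla v)\dd\tau
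\end{equation}
at $t=NT$. Young's inequality and the limit $N\to\infty$ give the bound for $\int_0^\infty\|\nabla v\|^2\dd t$. The bound for $\|v(t)\|$ at arbitrary times then follows from \eqref{energy} and \eqref{hardy}.
\end{proof}

\section{The linearized problem in the unstable case}\label{sec:unstable}

In this section we prove Theorem \ref{thm:lin}(b). Thus $\kappa:=\kappa(\xi)\le-\eps$, and $m_0:=1/|\kappa|$ lies between two positive constants. We fix an admissible $\delta$ and a constant $M$ with $M\ge1+\max(|\kappa|,|\kappa_\delta|)$ on $[0,\xi_1]$. For $m\in[m_0/2,2m_0]$ we put
\[
L:=mS,\qquad\lambda:=T^{-1-m},\qquad\text{so that}\quad\lambda e^{2s}=e^{2(s-S-L)}.
\]
We look for a $T$-periodic function $q$ such that $e^{\lambda t}q$ solves \eqref{linq} with $g=0$. To this end we consider the auxiliary problem
\begin{equation}\label{aux}
\Big(\frac{\mathrm d}{\mathrm dt}+\lambda\Big)\int_0^\infty e^{2s}q\bar p\dd s+\fb_t(q,p)=\frac4S\,(1-My)\,\overline{Y(p)},\qquad p\in\Y,
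\end{equation}
where $y:=\langle Y(q)\rangle$. It suffices to find $m$ for which $My=1$.

We embed $\Y$ into its antidual $\Y'$ by the scalar product $\int e^{2s}q\bar p\dd s$. Let $\W$ be the space of $T$-periodic functions with $q\in L^2(0,T;\Y)$ and $q'\in L^2(0,T;\Y')$.

\begin{lemma}\label{lem:aux}
Problem \eqref{aux} has a unique solution $q\in\W$. The number $y$ is real and depends continuously on $m$. Moreover, with $J$ as in Lemma \ref{lem:mean},
\begin{equation}\label{apriori}
\lambda\langle\|e^sq\|^2\rangle+\langle\|q\|_D^2\rangle+J^2\le\frac CS,\qquad|y|\le C.
\end{equation}
\end{lemma}

\begin{proof}
Let $q\in\W$ solve \eqref{aux} with $1-My$ replaced by $\sigma-My$, where $\sigma\in\{0,1\}$. The choice $p=p_*$ gives
\[
TY'=-\lambda TY-\fb_t(q,p_*)+\frac4S(\sigma-My)Y(p_*).
\]
Here $|Y(p_*)|\le C$ and $\lambda T=e^{-2mS}\le S^{-1/2}$. From \eqref{Y} we get
\[
J\le C\langle\|q\|_D\rangle+C\sigma/S.
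\]
Next we test with $q(t)$, take real parts and average over a period. The time derivative drops out. By Lemma \ref{lem:mean} and the choice of $M$,
\[
\lambda\langle\|e^sq\|^2\rangle+\frac\delta2\langle\|q\|_D^2\rangle+\frac4S|y|^2\le\frac{4\sigma}S|y|+CS^{-1/2}J^2.
\]
For large $S$ these two inequalities give $q=0$ if $\sigma=0$, and \eqref{apriori} if $\sigma=1$.

For existence we use the Fredholm alternative, with $T$ fixed. If the terms containing $\Gamma$, $\beta$ and $y$ are omitted, \eqref{aux} defines an isomorphism from $\W$ onto $L^2(0,T;\Y')$. This follows by expanding in a Fourier series in time and applying the Lax-Milgram lemma to each coefficient. By \eqref{Gamma} and \eqref{Y}, the omitted terms are bounded in $L^2(0,T;\Y')$ by a multiple of the norm of $q$ in $L^2((0,T)\times(0,\infty))$. The embedding of $\W$ into the latter space is compact. Indeed, $\Y$ is compactly embedded in $L^2(0,\infty)$, and the Fourier coefficients of $q$ satisfy $\sum|n|\,\|e^sq_n\|^2\le C(T)\|q\|_\W^2$. So the operator in \eqref{aux} is injective and Fredholm of index zero, hence invertible. It depends continuously on $\lambda$, and so does its inverse.

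Finally, only odd frequencies occur in \eqref{w}, so $\Gamma$ and $\beta$ change sign under $t\mapsto t+T/2$. Therefore $\overline{q(t+T/2)}$ also solves \eqref{aux}. By uniqueness it equals $q(t)$, and thus $y$ is real.
\end{proof}

\begin{lemma}\label{lem:asym}
Uniformly for $m\in[m_0/2,2m_0]$,
\[
1-My=\Big(\kappa+\frac1m\Big)y+O(S^{-1/2}).
\]
\end{lemma}

\begin{proof}
We test \eqref{aux} with an approximate solution of the adjoint problem. Put $b:=\omega(t)/4$, so that $bS=\xi a(t/T)$, and define
\[
Z(t,s):=\begin{cases}\dfrac{e^{2ibs}-1}{e^{2ibS}-1},&0\le s\le S,\\[3mm]
1-\dfrac{s-S}L,&S\le s\le S+L,\\[2mm]
0,&\text{for all other }s\in\R.\end{cases}
\]
The first expression means $s/S$ if $b=0$. It is a smooth function of $s/S\in[0,1]$ and $bS\in[-\xi_1,\xi_1]$, because $\xi_1<\pi$. Hence $Z$ is continuous, $|Z_s|+T|\partial_tZ_s|\le C/S$, and $|Z_{ss}|\le C/S^2$ away from the points $0$, $S$ and $S+L$. Moreover $\partial_tZ=0$ for $s\ge S$.

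Take $\rho\in C_c^\infty(0,1)$ with $\rho\ge0$ and $\int\rho=1$, and define $p$ by $\bar p:=\rho*Z_s$, the convolution being in $s$. Then $p(t)\in\Y$ is smooth, $T$-periodic and supported in $[0,S+L+1]$. The function $\partial_tp$ is supported in $[0,S+1]$, and
\begin{equation}\label{p}
|p|+T|\partial_tp|\le\frac CS,\qquad\|p_s\|+\|\bar p-Z_s\|\le\frac CS,\qquad Y(p)=1+O(S^{-1}).
\end{equation}
The last relation follows from \eqref{Y} and $(\rho*Z)(S)=1+O(S^{-1})$.

We insert $p(t)$ into \eqref{aux}, average over a period, and integrate the time derivative by parts. By \eqref{Gamma} and \eqref{p}, each of the integrals
\begin{gather*}
\int e^{2s}q\,\partial_t\bar p,\qquad\lambda\int e^{2s}q\bar p,\qquad\int q_s\bar p_s,\qquad\int\Gamma q\bar p,\\
\int(\beta-8b\one_{s<S})V\bar p,\qquad\int(4q+8ibV\one_{s<S})(\bar p-Z_s)
\end{gather*}
is bounded by $CS^{-1}\|q\|_D$. For the first two we use $T^{-1}e^{2s}=e^{2(s-S)}$ and $\lambda e^{2s}=e^{2(s-S-L)}$, together with the supports of $\partial_tp$ and $p$. For the last one we use $\|V\|_{L^2(0,S)}\le S\|q\|$. In view of \eqref{apriori}, there remains
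\begin{equation}\label{main}
\Big\langle\int_0^S(4q+8ibV)Z_s\dd s+\int_S^{S+L}4qZ_s\dd s\Big\rangle=\frac4S(1-My)+O(S^{-3/2}).
\end{equation}

Both integrals can be computed. On $(0,S)$ the function
\[
4Z_s-8ibZ=\frac{8ib}{e^{2ibS}-1}=\frac4S\big(c(bS)-ibS\big)
\]
does not depend on $s$. An integration by parts therefore gives
\[
\int_0^S(4q+8ibV)Z_s\dd s=\int_0^Sq\,(4Z_s-8ibZ)\dd s+8ibV(S)=\frac4S\big(c(bS)+ibS\big)V(S).
\]
The second integral equals $\frac4{mS}(V(S)-V(S+L))$. By \eqref{Y} and \eqref{apriori},
\begin{gather*}
\langle|V(S)-y|\rangle\le C\langle\|q\|\rangle+J\le CS^{-1/2},\\
\langle|V(S+L)|\rangle\le\big\langle\lambda^{1/2}\|e^sq\|\big\rangle\le CS^{-1/2},
\end{gather*}
where the second line uses $V(S+L)=-\int_{S+L}^\infty q$. Since $\langle c(bS)\rangle=\kappa$ and $\langle b\rangle=0$, the left-hand side of \eqref{main} is $\frac4S(\kappa+\frac1m)y+O(S^{-3/2})$.
\end{proof}

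\begin{proof}[Proof of Theorem \ref{thm:lin}(b)]
We have $1\le M+\kappa+1/m\le C$. Hence Lemma \ref{lem:asym} gives
\[
1-My=\frac{\kappa+1/m}{M+\kappa+1/m}+O(S^{-1/2}).
\]
By Lemma \ref{lem:aux} the left-hand side is a real and continuous function of $m$. If the constant $C_1$ is large enough, it is positive at $m=m_0-C_1S^{-1/2}$ and negative at $m=m_0+C_1S^{-1/2}$. So it vanishes at some $m$ in between.

For this $m$ the right-hand side of \eqref{aux} is zero, and $q\ne0$ because $y=1/M$. Thus $e^{\lambda t}v[q(t)]$ is a nontrivial solution of \eqref{lin} with $G=0$, and $e^{\lambda T}$ is an eigenvalue of $\U$. Since $\lambda=T^{-1-m}$, we obtain \eqref{rate}.
\end{proof}

\section{Solutions to the nonlinear problem}\label{sec:nl}

Now $v=u-w$ solves \eqref{lin} with $G=v\otimes v$. We begin with a criterion for decay.

\begin{lemma}\label{lem:decay}
If $v\in L^\infty(0,\infty;H)$ and $\nabla v\in L^2((0,\infty)\times\Omega)$, then $\|v(t)\|\to0$ as $t\to\infty$.
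\end{lemma}

\begin{proof}
The field $v$ solves the Stokes system with source $-\dv G_1$, where $G_1:=v\otimes v+w\otimes v+v\otimes w$. By \eqref{hardy} and Ladyzhenskaya's inequality
\begin{equation}\label{lady}
\|v\otimes v\|\le C\|v\|\,\|\nabla v\|,
\end{equation}
$G_1$ belongs to $L^2((0,\infty)\times\Omega)$. The energy estimate for the Stokes system gives, for $t\ge t_0$,
\[
\|v(t)-e^{-(t-t_0)A}v(t_0)\|^2\le\int_{t_0}^\infty\|G_1\|^2\dd\tau.
\]
As $A$ is nonnegative, self-adjoint and injective, $e^{-tA}\to0$ strongly. It remains to let first $t\to\infty$ and then $t_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nl}(a) and (b)]
For (a) we choose $\delta$ such that also $\frac\pi2-\eps\le(1-2\delta)\frac\pi2$. Then $c_\delta\ge0$. Lemmas \ref{lem:red} and \ref{lem:point}, together with \eqref{other}, give $\fa_t(\varphi,\varphi)\ge\delta\|\nabla\varphi\|^2$ for all $\varphi\in\V$ and all $t$. Since $(v\otimes v,\nabla v)=0$, we get
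\[
\frac{\mathrm d}{\mathrm dt}\|v\|^2+2\delta\|\nabla v\|^2\le0,
\]
and Lemma \ref{lem:decay} applies.

For (b) let $N(t):=\sup_{[0,t]}\|v\|^2+\int_0^t\|\nabla v\|^2\dd\tau$. We apply \eqref{linest} with the source $v\otimes v$ cut off after time $t$. By \eqref{lady} this gives
\[
N(t)\le C\|v_0\|^2+CN(t)^2.
\]
The function $N$ is continuous and $N(0)=\|v_0\|^2$. So $N(t)\le2C\|v_0\|^2$ for all $t$ if $\eta_0$ is small, and Lemma \ref{lem:decay} applies again.
\end{proof}

For part (c) we combine the usual invariant cone argument (cf.\ \cite[Chapter 5]{He}) with backward uniqueness. We need the latter in the following form, see \cite{BT}. Let $\varphi\in C([0,t_1];H)$ belong locally on $(0,t_1]$ to $L^2(D(A))\cap H^1(H)$, and suppose that
\[
\|\varphi'+A\varphi\|\le k(t)\|A^{1/2}\varphi\|\qquad\text{with }k\in L^2(0,t_1).
\]
Then $\varphi(t_1)=0$ implies $\varphi=0$.

\begin{proof}[Proof of Theorem \ref{thm:nl}(c)]
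Here $\alpha$ and $T$ are fixed. Let $\Phi:H\to H$ be the map $v_0\mapsto v(T)$ for the nonlinear problem. By \eqref{lady} and the implicit function theorem in the energy class, $\Phi$ is continuously differentiable, and its derivative is obtained by solving the linearized equation. In particular $\Phi(0)=0$ and $D\Phi(0)=\U$.

The operator $\U-e^{-TA}$ is compact. Indeed, let $f_j\rightharpoonup0$ in $H$, and let $v_j$ solve \eqref{lin} with $G=0$ and initial value $f_j$. The $v_j$ are bounded in the energy class and tend to zero in $L^2_{\rm loc}([0,T]\times\overline\Omega)$ by the Aubin-Lions lemma. Since $w$ decays at infinity, $|w||v_j|\to0$ in $L^2((0,T)\times\Omega)$. The energy estimate for the Stokes system then gives $v_j(T)-e^{-TA}f_j\to0$ in $H$.

Consequently the spectrum of $\U$ outside the closed unit disc is discrete. By Theorem \ref{thm:lin}(b) it is not empty. We choose $\mu\in(1,e^{\lambda T})$ such that the circle $|z|=\mu$ does not meet the spectrum. Then there are an invariant splitting $H=H_+\oplus H_-$ with $H_+\ne\{0\}$, a number $\gamma>0$, and an equivalent norm $|h|=\max(|h_+|,|h_-|)$ such that
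\[
|\U h_+|\ge(\mu+2\gamma)|h_+|,\qquad|\U h_-|\le(\mu-2\gamma)|h_-|.
\]
We take $\eta>0$ so small that
\[
|\Phi(f)-\Phi(\tilde f)-\U(f-\tilde f)|\le\gamma|f-\tilde f|\qquad\text{for }\|f\|,\|\tilde f\|\le\eta.
\]
Consider the open cone $\mathcal C:=\{h:|h_+|>|h_-|\}$. If $\|f\|,\|\tilde f\|\le\eta$ and $f-\tilde f\in\mathcal C$, then
\[
\Phi(f)-\Phi(\tilde f)\in\mathcal C,\qquad|\Phi(f)-\Phi(\tilde f)|\ge\mu|f-\tilde f|.
\]
Since $\mu>1$, two orbits that stay in the ball $\|f\|\le\eta$ forever cannot differ by an element of $\mathcal C$.

For $n\ge1$ the set
\[
E_n:=\{v_0\in\V:\ \|\Phi^j(v_0)\|\le\eta\text{ for all }j\ge n\}
\]
is closed in $\V$. We claim that its interior is empty. Let $v_0\in\V$. Then $v\in L^2(0,nT;H^2(\Omega)^2)$ by the classical regularity theory, so $u\in L^2(0,nT;L^\infty(\Omega)^2)$. The adjoint of the linearization at $u$ is the backward equation
\[
-\varphi'+A\varphi=\mathbb P\big(u\cdot\nabla\varphi+(\nabla\varphi)^{\mathrm T}u\big),
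\]
where $\mathbb P$ is the Helmholtz projection. Its right-hand side is bounded in $L^2$ by $2\|u\|_{L^\infty}\|\nabla\varphi\|$. By backward uniqueness the adjoint of $D\Phi^n(v_0)$ is injective. Hence $D\Phi^n(v_0)\V$ is dense in $H$, and there is $h\in\V$ with $D\Phi^n(v_0)h\in\mathcal C$. For all small $\theta>0$ we then have
\[
\Phi^n(v_0+\theta h)-\Phi^n(v_0)\in\mathcal C,
\]
so $v_0$ and $v_0+\theta h$ cannot both belong to $E_n$. This proves the claim.

By Baire's theorem, $\V\setminus\bigcup_nE_n$ is a dense $G_\delta$ subset of $\V$. For every $v_0$ in this set, $\|u(jT)-w(jT)\|>\eta$ for infinitely many $j$.
\end{proof}

\end{document}
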